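\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\kap}{\varkappa}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Fav}{Fav}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The Weyl--Berry law for thin self-conformal sets]
{The Weyl--Berry law for self-conformal sets at and below the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A fractal of dimension $D$ in $\R^d$ is expected to contribute a term of order
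$\lambda^{D/2}$ to the spectral asymptotics of the Dirichlet Laplacian. For
$D\le d-1$ this term is no larger than the classical error in Weyl's law, and waves
couple the fractal to itself across all scales. We prove the expected law in this
range, without averaging in $\lambda$. Let $F$ be a non-lattice self-conformal set
with the Open Set Condition and $d-2<D<d$, purely unrectifiable if $D=d-1$. Then its
scattering phase is asymptotic to $c\lambda^{D/2}$ with $c>0$. For $D=d-1$, cutting
$F$ out of a drum that obeys Weyl's two-term law lowers the eigenvalue counting
function by the same amount. There is a limit formula for $c$, and a periodic
version for lattice sets. Sets with $D\le d-2$ do not affect the spectrum.

The proof combines a perturbation determinant, the weak type estimate for triangular
truncation, and the Besicovitch--Federer projection theorem. It yields a Tauberian
theorem that needs no self-conformality. It also bounds the scattering phase of any
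compact null set by its covering number at the wavelength.
\end{abstract}

\maketitle

\section{Introduction}

Take a compact set $F\subset\R^d$, $d\ge2$, that is the union of finitely many
conformally contracted copies of itself, subject to the Open Set Condition. Write $D$
for its dimension. Bohl \cite{Bo} proved that the rescaled volume and, under further
hypotheses, the curvatures of its parallel sets converge in the Ces\`aro sense. One of
his motives was the Weyl--Berry problem: how does such a set show in the spectrum of
the Laplacian? We answer this for thin sets, $D\le d-1$.

Impose a Dirichlet condition on $F$. One can listen to it in two ways. Inside a
bounded open set $\Omega\supset F$, it lowers the number $N_\Omega(\lambda)$ of
Dirichlet eigenvalues up to $\lambda$ to $N_{\Omega\setminus F}(\lambda)$. In free
space, the role of this difference is taken by the scattering phase $\xi(\lambda)$.
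For non-lattice $F$ we prove, as $\lambda\to\infty$,
\begin{align}
\xi(\lambda)&=(c+o(1))\,\lambda^{D/2}, && d-2<D<d, \label{eq:I1}\\
N_\Omega(\lambda)-N_{\Omega\setminus F}(\lambda)&=(c+o(1))\,\lambda^{D/2},
&& d-1\le D<d. \label{eq:I2}
\end{align}
The constant $c$ is positive. Up to normalization it is the Minkowski content of $F$,
with the ball replaced by a Brownian loop. In \eqref{eq:I2} the outer drum $\Omega$
should obey a two-term Weyl law, as boxes and balls do.

Two conditions on $F$ enter.
\begin{enumerate}
\item The bound $D>d-2$ is necessary. Otherwise $F$ has capacity zero and both left
sides vanish.
\item If $D=d-1$, we assume $F$ is purely unrectifiable. This takes the place of the
dynamical hypothesis in Ivrii's theorem \cite{Iv}. Almost no ray meets such a set, and
yet it contributes at the same order as a smooth wall.
\end{enumerate}

The dimension $d-1$ is critical for the following reason. At distance $\rho$ from the
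boundary, the spectral function differs from the free one by
$O(\lambda^{(d-1)/2}/\rho)$ \cite[Corollary 3.1]{Sa}. Integrate this over the points
more than $L$ wavelengths from $F$. For $D>d-1$ the result is
$O(L^{d-1-D}\lambda^{D/2})$, so the problem is local. For $D=d-1$ it is
$O(\lambda^{D/2}\log\lambda)$, and for $D<d-1$ it is $O(\lambda^{(d-1)/2})$. Either
error hides the term we seek. Our proof happens to cover $D>d-1$ as well, but its
purpose is the range $D\le d-1$.

The conjecture goes back to Berry \cite{Be}. Brossard and Carmona \cite{BC} showed
that Minkowski dimension and capacity are the relevant notions, and studied the heat
trace. Lapidus \cite{Lap} proved the remainder estimate $O(\lambda^{D/2})$ for
$D>d-1$; see \cite{KS} for recent work. A coefficient proportional to the Minkowski
content is correct on the line \cite{LP1} and wrong in higher dimensions
\cite{LP2,SC}. Second terms of counting functions were found for special geometries
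\cite{FV,LV,MV}. For the scattering phase, the classical asymptotics concern smooth
obstacles \cite{JK,PP,Me}. Christiansen \cite{Ch} admits rough ones, with errors of
order at least $\lambda^{(d-1)/2}$. Scattering by general compact sets is studied in
\cite{CS}. We know of no earlier asymptotic formula of the type \eqref{eq:I1} or
\eqref{eq:I2} for a fractal of dimension $D\le d-1$.

After averaging in $\lambda$, both formulas follow from renewal theory. The difficulty
is to remove the average, because their left sides are not monotone. We write $\pi\xi$
as the argument of a determinant. Pointwise estimates of spectral shift functions from
such representations go back to Sobolev \cite{So} and Pushnitski \cite{Pu}. Three
steps then move the energy from the complex plane to the real axis.
\begin{enumerate}
\item A wave travelling in a narrow cone of directions only moves forward. So its
propagator is triangular, and Macaev's theorem bounds it uniformly in all distances.
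\item The long range coupling is negligible. For $D<d-1$ it is square summable. For
$D=d-1$ it has almost low rank, since unrectifiable sets cast no shadow.
\item The modulus of the determinant limits the number of small singular values, so
negligible perturbations do not move its argument. The device is borrowed from the
continuity proof for densities of states in \cite{CrS}.
\end{enumerate}

\section{Preliminaries}

\subsection{Self-conformal sets and dynamics}

\begin{assumption}\label{ass:model}
Let $W\subset\R^d$ be bounded, open and connected. Let $\phi_i:W\to W$, $i\in I$,
$2\le|I|<\infty$, be injective conformal contractions that extend conformally to a
neighborhood of $\overline W$. Suppose there is a nonempty open set $O$ with
$\overline O\subset W$ whose images $\phi_iO$ are disjoint subsets of $O$. The
\emph{self-conformal set} is the nonempty compact set $F=\bigcup_i\phi_iF$.
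\end{assumption}

For a word $\omega\in I^n$ put $\phi_\omega=\phi_{\omega_1}\circ\dots\circ\phi_{\omega_n}$.
The following facts are standard; see \cite{MU} and \cite[Section 2.1]{Bo}. The set $F$
carries a probability measure $\mu$ with
\begin{equation}\label{eq:mu}
\mu B(y,r)\asymp r^D\quad(y\in F,\ r\le1),\qquad
\int f\,d\mu=\sum_{\omega\in I^n}\int|\phi_\omega'|^D\,f\circ\phi_\omega\,d\mu .
\end{equation}
Uniformly in $\omega$ and $y\in F$, for $x\in F$ and for $x$ near $y$ respectively,
\begin{equation}\label{eq:dist}
|\phi_\omega x-\phi_\omega y|\asymp|\phi_\omega'(y)|\,|x-y|,\qquad
\|\phi_\omega'(y)^{-1}\phi_\omega'(x)-\mathrm{id}\|\le C|x-y| .
\end{equation}
By \cite{PRSS} we may assume $O$ meets $F$. Then $\mu O=1$, and for Borel $E\subset O$,
\begin{equation}\label{eq:local}
F\cap\phi_\omega O=\phi_\omega(F\cap O),\qquad
\mu(\phi_\omega E)=\int_E|\phi_\omega'|^D\,d\mu .
\end{equation}

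We identify $\mu$-almost every point with its code in $I^{\mathbb N}$. Set
$\tau_\omega(y)=-\log|\phi_\omega'(y)|$ and $\tau(\phi_iy)=\tau_i(y)$. The system is
\emph{lattice} if $\tau$ is cohomologous to a function with values in some
$a\mathbb Z$; then $a>0$ denotes the largest such number. It is non-lattice, for
instance, if two of the maps have incommensurable $\tau_i$ at their fixed points.

\begin{fact}[Lalley {\cite[Theorems 1--3]{La}}]\label{fact:lalley}
The function $e^{-Dt}\#\{\omega:\tau_\omega(y)\le t\}$ is bounded uniformly in $t$ and
$y$. For each $y$ it converges as $t\to\infty$ in the non-lattice case, and along
$t\in s+a\mathbb N$ for almost every $s$ in the lattice case.
\end{fact}

\subsection{Scattering phase}

We use Krein's theorem \cite[Chapter 8]{Ya}. Let $A,B$ be bounded and self-adjoint,
with $A-B$ of trace class. Then there is a real function $\xi_{A,B}$ with
$\|\xi_{A,B}\|_{L^1}\le\|A-B\|_1$ and
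\begin{equation}\label{eq:krein}
\log\det\bigl(1+(A-B)(z-A)^{-1}\bigr)=\int\frac{\xi_{A,B}(x)}{z-x}\,dx,\qquad z\notin\R .
\end{equation}
It is additive: $\xi_{A,B}+\xi_{B,B'}=\xi_{A,B'}$.

Now let $F$ be any compact Lebesgue null set. Let $H=-\Delta$ on $L^2(\R^d)$, and let
$H_F$ be the Dirichlet Laplacian of $\R^d\setminus F$. For $A=e^{-tH}$ and
$B=e^{-tH_F}$ the difference is of trace class (Lemma \ref{lem:V}), and
$\xi(\lambda)=\xi_{A,B}(e^{-t\lambda})$ does not depend on $t$. This is the
\emph{scattering phase}, or spectral shift function. The scattering matrix has
determinant $e^{-2\pi i\xi(\lambda)}$ for almost every $\lambda$.

Let $\beta$ be the range of a Brownian bridge from $0$ to $0$ in unit time, with
generator $\Delta$. By the trace formula and the Feynman--Kac formula,
\begin{equation}\label{eq:heat}
t\int_0^\infty e^{-t\lambda}\xi(\lambda)\,d\lambda=\tr(e^{-tH}-e^{-tH_F})
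=(4\pi t)^{-d/2}\,\E\,|F+\sqrt t\,\beta| .
\end{equation}
The corresponding traces in $\Omega\supset F$ converge to this one as
$\Omega\uparrow\R^d$. So $\xi$ is the weak limit of
$N_\Omega-N_{\Omega\setminus F}$, and $\xi\ge0$.

For $k>0$ and $0<\eta\le1$ put
\begin{equation}\label{eq:Phi}
\Phi_k(\eta)=\int_0^\infty\frac{\xi(k^2t)}{e^{t-1-i\eta}-1}\,dt .
\end{equation}
The imaginary part of the kernel is $\pi\mathcal P_\eta(t)$, where
$\mathcal P_\eta(t)=\sin\eta\,/\,\bigl(2\pi(\cosh(t-1)-\cos\eta)\bigr)$ is a positive
approximate identity. To speak of $\xi$ at every point, we choose the representative
$\xi(k^2)=\pi^{-1}\liminf_{\eta\to0}\Im\Phi_k(\eta)$. It agrees with any other
representative wherever that one is continuous.

\subsection{Remaining notation}

We write $E_r$ for the closed $r$-parallel set of $E$. The invariant measure of the
set of lines that meet $E$ is $\Fav E$. The size of the shadows of $F$ is measured by
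\[
\vartheta(\eps)=\sup_{x\in\R^d,\ 0<r\le1}r^{1-d}\,\Fav\bigl((F\cap B(x,r))_{\eps r}\bigr).
\]

The singular values of a compact operator are $s_1\ge s_2\ge\cdots$. Its trace norm is
$\|\cdot\|_1$ and its Hilbert--Schmidt norm is $\|\cdot\|_2$. Define
\[
\ell(Y)=\sum_j\log(1+s_j(Y))\le\|Y\|_1 .
\]
Then $\ell(Y+Y')\le\ell(Y)+\ell(Y')$, and $\ell(UYU')\le\max(1,\|U\|\|U'\|)\,\ell(Y)$.
The eigenvalues $\nu_j$ of $Y$ satisfy Weyl's inequality
$\sum\log(1+|\nu_j|)\le\ell(Y)$. See \cite{Si}.

\begin{fact}[Macaev; see {\cite[Chapter III]{GK}}]\label{fact:macaev}
Let $E_n$, $n\in\mathbb Z$, be mutually orthogonal projections, and let $Y$ be of trace
class. Then $s_j\bigl(\sum_{m>n}E_mYE_n\bigr)\le C\|Y\|_1/j$ with an absolute constant.
\end{fact}

\section{Main result and limit formula}

\begin{assumption}[Outer drum]\label{ass:drum}
The set $\Omega\supset F$ is bounded and open, and for some constants $b_0,b_1$,
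\[
N_\Omega(\lambda)=b_0\lambda^{d/2}+b_1\lambda^{(d-1)/2}+o(\lambda^{D/2}).
\]
\end{assumption}

For $D=d-1$ this holds for boxes, for balls, and under the hypotheses of \cite{Iv}.

\begin{thm}\label{thm:main}
Let $F$ be self-conformal (Assumption \ref{ass:model}) of dimension $d-2<D<d$. If
$D=d-1$, suppose $F$ is purely $(d-1)$-unrectifiable.
\begin{enumerate}
\item In the non-lattice case, the limit
\begin{equation}\label{eq:c}
c=\frac{1}{(4\pi)^{d/2}\,\Gamma(1+D/2)}\ \lim_{r\to0}r^{D-d}\,\E\,|F+r\beta|
\end{equation}
exists in $(0,\infty)$, and $\xi(\lambda)=(c+o(1))\lambda^{D/2}$ as $\lambda\to\infty$.
If $D\ge d-1$ and Assumption \ref{ass:drum} holds, then also
\[
N_{\Omega\setminus F}(\lambda)=b_0\lambda^{d/2}+b_1\lambda^{(d-1)/2}-c\lambda^{D/2}
+o(\lambda^{D/2}).
\]
\item In the lattice case, there is a bounded, $a$-periodic function $c(s)\ge0$ with
positive mean such that, for almost every $s$, both asymptotic formulas hold with
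$c=c(s)$ along the sequence $\lambda=e^{2(s+na)}$, $n\to\infty$.
\end{enumerate}
\end{thm}

Self-conformality serves only to produce the limit \eqref{eq:c}. The rest of the
argument uses the following geometric property.

\begin{assumption}\label{ass:geo}
The set $F$ is compact, and $0<D<d$. For all $x$ and $0<\eps\le r$, the set
$F\cap B(x,r)$ can be covered by $C(r/\eps)^D$ balls of radius $\eps$. If $D=d-1$, then
also $\vartheta(\eps)\to0$ as $\eps\to0$.
\end{assumption}

\begin{thm}[Tauberian theorem]\label{thm:tauber}
Under Assumption \ref{ass:geo}, the ratio $\xi(\lambda)/\lambda^{D/2}$ converges if and
only if the limit \eqref{eq:c} exists. In that case it converges to $c$. If moreover
$D\ge d-1$, then \eqref{eq:I2} holds under Assumption \ref{ass:drum}.
\end{thm}

\begin{thm}[Universal bound]\label{thm:bound}
Let $F$ be any compact null set, and let $k>0$. If $F$ meets $M$ cubes of a grid of
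side $1/k$, then $0\le\xi(k^2)\le C_dM$.
\end{thm}

\begin{rem}
Four questions are left open here. We do not decide whether $c(s)$ is non-constant, or
whether every $s$ is admissible. We do not treat rectifiable $F$ of dimension $d-1$,
where the classical problem of periodic rays returns. And we do not claim
\eqref{eq:I2} for $D<d-1$. There, the $\lambda^{D/2}$ levels nearest to $\lambda$ lie
far below the resolution of Weyl's law for $\Omega$.
\end{rem}

\section{Proofs}

\subsection{Exposing a determinant}

We dilate space so that the wave number becomes one. The obstacle turns into a trace
class perturbation of the heat operator, spread over unit cells.

Fix $k$, and put $K=kF$, $\rho=\dist(\cdot,K)$ and $w=e^{-\rho}$. Let $M$ be an upper
bound for the number of unit grid cubes that meet $K$. Under Assumption \ref{ass:geo} we
take $k\ge1$ and $M=Ck^D$. Summing exponentials over the cubes gives
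\begin{equation}\label{eq:w}
\int w^2\le\int w\le CM .
\end{equation}
Write $A_t=e^{-tH}$, $B_t=e^{-tH_K}$ and $V_t=A_t-B_t$. We omit the index when $t=1$.

\begin{lem}\label{lem:V}
The operator $\widetilde V=w^{-1}Vw^{-1}$ satisfies $\|\widetilde V\|\le C$ and
$\|\widetilde V\|_1\le CM$.
\end{lem}

\begin{proof}
The kernel of $V_{1/2}$ is the free heat kernel times the probability that the bridge
from $x$ to $y$ hits $K$. If $\rho(x)\ge2|x-y|$, the bridge must deviate from the
segment by $\rho(x)/2$. Otherwise the heat kernel itself is small. By symmetry,
\begin{equation}\label{eq:gauss}
0\le V_{1/2}(x,y)\le C\exp\bigl(-c_0(|x-y|^2+\rho(x)^2+\rho(y)^2)\bigr).
\end{equation}
We have $V=A_{1/2}V_{1/2}+V_{1/2}B_{1/2}$, so
\[
\widetilde V=(w^{-1}A_{1/2}w^2)(w^{-2}V_{1/2}w^{-1})
+(w^{-1}V_{1/2}w^{-2})(w^2B_{1/2}w^{-1}).
\]
Since $\rho$ is $1$-Lipschitz, each of the four factors has a kernel bounded by
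$Ce^{-|x-y|}w(y)$. So it is bounded, and its Hilbert--Schmidt norm is at most
$C\sqrt M$.
\end{proof}

On the closure $\mathfrak H$ of the range of $\widetilde V$, put
$J=\operatorname{sgn}\widetilde V$. Let $\Lambda=|\widetilde V|^{1/2}$ and
$G=\Lambda w$, so that $V=G^*JG$. For $0<\eta\le1$ define
\[
z=e^{-1-i\eta},\qquad X(\eta)=G(z-A)^{-1}G^*,\qquad Q(\eta)=J+X(\eta).
\]
As $G^*$ is injective on $\mathfrak H$ and $\Im z<0$, the operator $\Im X(\eta)$ is
positive definite. So $Q(\eta)$ lies in the convex set $\mathcal D$ of
Lemma \ref{lem:arg} in the appendix, on which $\arg Q=\arg\det JQ$ is well defined.
Substituting $x=e^{-t}$ in \eqref{eq:krein} gives
\begin{equation}\label{eq:det}
\Re\Phi_k(\eta)=\log|\det JQ(\eta)|,\qquad \Im\Phi_k(\eta)=\arg Q(\eta).
\end{equation}

\subsection{Passing to the real axis}

The heat trace controls $\Phi_k(\eta)$ for fixed $\eta$ and large $k$. The scattering
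phase needs the opposite order of limits. This section exchanges them. All wave
propagation is packed into the next statement, which is proved in Sections
\ref{sec:oneway}--\ref{sec:shadow}.

\begin{prop}\label{prop:uniform}\
\begin{enumerate}
\item For every compact null set, $\ell(X(\eta))\le C_dM$.
\item Under Assumption \ref{ass:geo},
\[
\lim_{\delta\to0}\ \limsup_{k\to\infty}\ \sup_{\eta,\eta'\le\delta}
k^{-D}\ell\bigl(X(\eta)-X(\eta')\bigr)=0 .
\]
\item If also $D\ge d-1$, the same holds with $\Im X(\eta)$ in place of
$X(\eta)-X(\eta')$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Combine \eqref{eq:det}, Lemma \ref{lem:arg}(1) and Proposition \ref{prop:uniform}(1).
\end{proof}

Let Assumption \ref{ass:geo} hold. Then $k^{-D}\xi(k^2t)\le C(1+t)^{D/2}$ for $k\ge1$.
Call a sequence $k_n\to\infty$ \emph{regular with value $c$} if
\begin{enumerate}
\item[(i)] the measures $k_n^{-D}\xi(k_n^2t)\,dt$ converge vaguely to some $g(t)\,dt$, and
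\item[(ii)] $\Phi_\infty(\eta)=\int_0^\infty g(t)(e^{t-1-i\eta}-1)^{-1}dt$ has a finite
limit $\Phi_\infty(0)$ as $\eta\to0$, with $\Im\Phi_\infty(0)=\pi c$.
\end{enumerate}
Then $k_n^{-D}\Phi_{k_n}(\eta)\to\Phi_\infty(\eta)$ for each $\eta>0$. Any sequence $k_n'$
with $k_n'/k_n\to1$ is regular with the same value.

\begin{prop}[Core of the proof]\label{prop:core}
Let $k=k_n$ be regular with value $c$, and let $\eta_n\to0$. If $Q_n\in\mathcal D$
satisfies $\ell(Q_n-Q(\eta_n))=o(k^D)$, then $\arg Q_n=(\pi c+o(1))k^D$. In particular,
$\xi(k^2)=(c+o(1))k^D$.
\end{prop}

\begin{proof}
Put $C_1=|\Phi_\infty(0)|+1$. Fix a small $\delta>0$, and let $n$ be large. By
\eqref{eq:det},
\[
\sum\log s=\log|\det JQ(\delta)|\ge-C_1k^D,
\]
where $s$ runs over the eigenvalues of $|Q(\delta)|$ other than $1$. The $j$-th largest
one above $1$ is at most $1+s_j(X(\delta))$. So those above $1$ contribute at most
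$\ell(X(\delta))\le Ck^D$. Hence at most $C_2k^D/\log(1/\eps)$ eigenvalues lie below any
given $\eps<1$. The constant $C_2$ depends on neither $\delta$ nor $\eps$.

Lemma \ref{lem:arg}(2) now gives
\[
k^{-D}|\arg Q_n-\arg Q(\delta)|\le\frac{2\pi C_2}{\log(1/\eps)}
+\frac{45}{\eps^2}\,k^{-D}\ell\bigl(X(\eta_n)-X(\delta)\bigr)+o(1).
\]
As $n\to\infty$, we have $k^{-D}\arg Q(\delta)\to\Im\Phi_\infty(\delta)$. Next let
$\delta\to0$, using Proposition \ref{prop:uniform}(2), and finally let $\eps\to0$.

For the last assertion, choose $\eta_n\le1/n$ with
$|\Im\Phi_k(\eta_n)-\pi\xi(k^2)|\le1$, and take $Q_n=Q(\eta_n)$.
\end{proof}

\subsection{One-way waves and triangular truncation}\label{sec:oneway}

The symbol of $(z-A)^{-1}$ is singular on the unit sphere. We cut the sphere into caps.
The part that belongs to one cap propagates forward along an axis. Slicing space
across that axis makes it a triangular matrix.

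For a bounded operator $Z$ on $L^2(\R^d)$, put $[Z]=\ell(\Lambda Z\Lambda)/M$. This is
subadditive, and $[Z^*]=[Z]$.

\begin{lem}\label{lem:rules}
Let $0\le\alpha\le C_0$. Each of the following conditions implies
$[Z]\le C\sqrt\alpha$, where $C$ depends on $d$ and $C_0$.
\begin{enumerate}
\item[(a)] $\|Z\|^2\le\alpha$.
\item[(b)] $\|Z\|_2^2\le\alpha M$.
\item[(c)] $\rank Z\le\alpha M$, and $s_j(Z)\le C_0M/j$ for all $j$.
\item[(d)] $s_j(Z)\le\alpha M/j$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{lem:V} gives $\|\Lambda\|\le C$ and $\|\Lambda\|_2^2\le CM$. Cases (a) and
(b) follow from $\ell\le\|\cdot\|_1$. In case (c), use $\log(1+x)\le\sqrt x$ to get
$\ell(Z)\le C\sum_{j\le\alpha M}\sqrt{M/j}$. In case (d), split off the
$\lfloor\sqrt\alpha M\rfloor$ largest singular values. By the same estimate, that part
has $\ell\le2\alpha^{3/4}M$. The rest has norm at most $\sqrt\alpha$.
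\end{proof}

Let $p$ be the Fourier variable, $P=-i\nabla$ and $\zeta=1+i\eta$. Choose finitely many
real $\psi_\nu\in C_c^\infty(\R^d)$ whose sum $\psi$ equals $1$ near the unit sphere.
Arrange that each $\psi_\nu$ is supported in $\{p_1>\frac12,\ |p'|<\frac12\}$, in its
own orthonormal coordinates $p=(p_1,p')$. For $|p'|\le\frac34$ put
\[
\kap_\eta(p')=\sqrt{\zeta-|p'|^2},\qquad
b_\nu(p')=\frac{\psi_\nu(\kap_0(p'),p')}{2\kap_0(p')} .
\]
Then $\Im\kap_\eta\ge c_0\eta$, and $\kap_\eta-\kap_0$ is $O(\eta)$ with all its
derivatives. We decompose
\begin{equation}\label{eq:symbol}
\frac1{z-e^{-|p|^2}}=e^\zeta\sum_\nu\frac{b_\nu(p')}{p_1-\kap_\eta(p')}
+m_\eta'(p)+m_\eta''(p),
\end{equation}
where
\[
m_\eta'=\frac{e^\zeta}{1-e^{\zeta-|p|^2}}-\frac{e^\zeta\psi}{|p|^2-\zeta},\qquad
m_\eta''=e^\zeta\sum_\nu\frac{\psi_\nu/(p_1+\kap_\eta)-b_\nu}{p_1-\kap_\eta}.
\]
The function $m'_\eta$ is continuous in $\eta\in[0,1]$ with values in $L^\infty$. In
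each term of $m''_\eta$, the numerator is $O(\min(1,|p_1-\kap_0|+\eta))$. The
denominator is at least a constant times $|p_1-\kap_0|+\eta$ in modulus. So the term
is dominated by $C(1+|p_1|)^{-1}1_{|p'|<1/2}$, and $m''_\eta\to m''_0$ in $L^2$.

Put $m_\eta=m'_\eta+m''_\eta$, and note that $m_0$ is real. For any multiplier $m$ we
have $\|w\,m(P)\|_2\le C\|w\|_{L^2}\|m\|_{L^2}$. So Lemma \ref{lem:rules}(a),(b) give,
uniformly in $k$,
\begin{equation}\label{eq:rem}
[w\,m_\eta(P)\,w]\le C,\qquad
\lim_{\eta\to0}\,[w\,(m_\eta-m_0)(P)\,w]=0 .
\end{equation}
With $Z_\nu(\eta)=w\,b_\nu(P')(P_1-\kap_\eta(P'))^{-1}w$, we have
\begin{equation}\label{eq:X}
X(\eta)=\Lambda\Bigl(e^\zeta\sum_\nu Z_\nu(\eta)+w\,m_\eta(P)\,w\Bigr)\Lambda .
\end{equation}

Fix $\nu$ and drop it from the notation. Let $\mathfrak k\subset L^2(\R^{d-1})$ consist
of the functions with Fourier support in $|p'|\le\frac12$. On it,
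$U(s)=e^{is\kap_\eta(P')}$, $s\ge0$, is a contraction semigroup. Regard $f$ and $w$ as
functions of $x_1$ whose values are functions of $x'$. Integrating over $p_1$ gives
\begin{equation}\label{eq:oneway}
(Z(\eta)f)(x_1)=i\,w(x_1)\int_{y_1<x_1}U(x_1-y_1)\,b(P')\,w(y_1)f(y_1)\,dy_1 .
\end{equation}
This formula also makes sense for $\eta=0$.

Let $L\ge1$, and let $E_n$ restrict functions to the slab
$\Sigma_n=[nL,(n+1)L)\times\R^{d-1}$. Write $Z=Z^{\rm diag}+Z^{\rm off}$, where
$Z^{\rm diag}=\sum_nE_nZE_n$. Plancherel's theorem in $x'$ and \eqref{eq:w} give
\begin{equation}\label{eq:diag}
\|Z^{\rm diag}(\eta)\|_2^2\le CLM,\qquad
\|Z^{\rm diag}(\eta)-Z^{\rm diag}(0)\|_2^2\le CL^3\eta^2M .
\end{equation}
Define the emission $T_n:L^2(\Sigma_n)\to\mathfrak k$ and the reception
$S_n:\mathfrak k\to L^2(\Sigma_n)$ by
\[
T_nf=\int_{nL}^{(n+1)L}U((n+1)L-y_1)\,b(P')\,w(y_1)f(y_1)\,dy_1,\qquad
S_ng=i\,w\,U(x_1-nL)g .
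\]
Again by Plancherel,
\begin{equation}\label{eq:ST}
\sum_n\bigl(\|S_n\|_2^2+\|T_n\|_2^2\bigr)\le CM,\qquad
\sum_n\|T_n(\eta)-T_n(0)\|_2^2\le CL^2\eta^2M .
\end{equation}
For any sequence of Hilbert--Schmidt operators $Y_n:L^2(\Sigma_n)\to\mathfrak k$, put
\[
\mathcal Z(Y)=\sum_{m>n}S_m\,U(L)^{m-n-1}\,Y_n .
\]
Then $Z^{\rm off}=\mathcal Z(T)$ by \eqref{eq:oneway}.

\begin{lem}\label{lem:tri}
We have $\rank\mathcal Z(Y)\le\sum_n\rank Y_n$ and
\[
s_j(\mathcal Z(Y))\le\frac{C\sqrt M}{j}\Bigl(\sum_n\|Y_n\|_2^2\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
The first claim is clear. For the second, dilate the contraction $U(L)$: there are an
isometry $\iota$ and a unitary $\mathcal U$ with $U(L)^j=\iota^*\mathcal U^j\iota$ for
$j\ge0$. Then $\mathcal Z(Y)$ is the triangular truncation of
\[
\Bigl(\sum_mS_m\iota^*\mathcal U^{m-1}\Bigr)\Bigl(\sum_n\mathcal U^{-n}\iota Y_nE_n\Bigr).
\]
The terms of the first sum have orthogonal ranges, and those of the second have
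orthogonal domains. So their squared Hilbert--Schmidt norms add. Now apply
\eqref{eq:ST} and Fact \ref{fact:macaev}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}(1)]
Take $L=1$. By \eqref{eq:diag}, \eqref{eq:ST} and Lemmas \ref{lem:tri} and
\ref{lem:rules}(b),(d),
\begin{equation}\label{eq:tZ}
[t\,Z_\nu(\eta)]\le C\sqrt{|t|}\qquad(t\in\mathbb C,\ |t|\le3).
\end{equation}
Insert this and \eqref{eq:rem} into \eqref{eq:X}.
\end{proof}

For the other two parts, \eqref{eq:rem} and \eqref{eq:tZ} let us replace $e^\zeta$ by
$e$ and $m_\eta$ by $m_0$ in \eqref{eq:X}. Only the operators $Z_\nu(\eta)$ remain to be
studied.

\subsection{Transparency below the critical dimension}

Intensity decays like distance to the power $1-d$. If $D<d-1$, then $K$ has too few
cells at large distances to make up for this.

\begin{proof}[Proof of Proposition \ref{prop:uniform}(2) for $D<d-1$]
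By \eqref{eq:oneway}, $Z(\eta)$ has the kernel $w(x)\mathcal K_\eta(x-y)w(y)$, where
\[
\mathcal K_\eta(x)=\frac{i\,1_{x_1>0}}{(2\pi)^{d-1}}\int e^{i(x'\cdot p'+x_1\kap_0)}\,
b\,e^{ix_1(\kap_\eta-\kap_0)}\,dp' .
\]
The amplitude $b\,e^{ix_1(\kap_\eta-\kap_0)}$ has uniformly bounded derivatives, because
$(x_1\eta)^je^{-c_0x_1\eta}$ is bounded for each $j$. The Hessian of $\kap_0$ is
nondegenerate. So the method of stationary phase gives
$|\mathcal K_\eta(x)|^2\le C(1+|x|)^{1-d}$. Directly from the formula,
$|\mathcal K_\eta(x)-\mathcal K_{\eta'}(x)|\le C\delta|x|$ for $\eta,\eta'\le\delta$.

Assumption \ref{ass:geo} yields $\int_{B(y,R)}w^2\le CR^D$ for all $y$ and $R\ge1$.
Split the kernel at $|x-y|=R$, and sum the outer part over dyadic shells:
\[
\|Z(\eta)-Z(\eta')\|_2^2\le CM\bigl(\delta^2R^{2+D}+R^{D-d+1}\bigr).
\]
Let $\delta\to0$ and then $R\to\infty$, and use Lemma \ref{lem:rules}(b).
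\end{proof}

\subsection{Shadows at the critical dimension}\label{sec:shadow}

For $D=d-1$, every dyadic shell contributes equally to the sum above. We use a
different mechanism. A cluster of $L^D$ cells radiates only along the lines that pass
near it. If those lines are few, the emission has almost low rank. In this section
$D\ge d-1$.

\begin{lem}\label{lem:shadow}
Let $\eta=0$, $L\ge8$ and $k\ge\sqrt d\,L$. Then
\[
\sum_n\tr\min(1,T_nT_n^*)\le\alpha M,\qquad
\alpha=\alpha(L)=C\bigl(L^{-1/3}+L^{d-1-D}\vartheta(2L^{-1/3})\bigr).
\]
In particular, $\alpha(L)\to0$ as $L\to\infty$.
\end{lem}

\begin{proof}
The unit vectors
$\varphi_{q,v}(x')=(\pi L)^{-(d-1)/4}e^{-|x'-q|^2/(2L)+iv\cdot x'}$ resolve the identity
of $L^2(\R^{d-1})$ with respect to $(2\pi)^{1-d}dq\,dv$. Jensen's inequality for the
concave function $\min(1,\cdot)$ gives the Berezin--Lieb bound
\begin{equation}\label{eq:BL}
\tr\min(1,T_nT_n^*)\le C\int\min\bigl(1,\|T_n^*\varphi_{q,v}\|^2\bigr)\,dq\,dv .
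\end{equation}
Here $T_n^*\varphi_{q,v}=w\,u_{q,v}$ on $\Sigma_n$, where
\[
u_{q,v}(y)=\bigl(e^{is\kap_0(P')}b(P')\varphi_{q,v}\bigr)(y'),\qquad
s=y_1-(n+1)L\in[-L,0].
\]

For $|v|\le\frac34$, this wave follows the ray $y'=q+sv/\kap_0(v)$. Indeed, apply
Plancherel's theorem. We have $-\nabla\kap_0(p')=p'/\kap_0(p')$, and $\varphi_{q,v}$ has
frequency width $L^{-1/2}$. Hence
\[
\int|y'-q-sv/\kap_0(v)|^2\,|u_{q,v}(y)|^2\,dy'\le CL .
\]
The modulus $|u_{q,v}(y)|$ depends on $y'$ and $q$ only through $y'-q$. So we may
integrate over $q$ instead of $y'$. Fix $y$. By Chebyshev's inequality, the pairs
$(q,v)$ with $|v|\le\frac34$ and $|y'-q-sv/\kap_0(v)|>L^{2/3}$ contribute at most
$CL^{-1/3}$ to $\int|u_{q,v}(y)|^2dq\,dv$. The pairs with $|v|>\frac34$ contribute
$O(e^{-c_0L})$, because $b$ is supported in $|p'|<\frac12$. The whole integral is bounded.

Call $(q,v)$ \emph{shaded} if $|v|\le\frac34$ and the part of its ray inside $\Sigma_n$
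comes within $2L^{2/3}$ of $K$. If $|v|\le\frac34$ and the pair is not shaded, that part
of the ray stays more than $L^{2/3}$ from every $y$ with $\rho(y)\le L^{2/3}$. So all
unshaded pairs together contribute to \eqref{eq:BL} at most
\[
CL^{-1/3}\int_{\Sigma_n}w^2+Ce^{-L^{2/3}}\int_{\Sigma_n}w .
\]
Summed over $n$, this is at most $CL^{-1/3}M$.

The shaded pairs contribute at most their measure, and $dq\,dv$ is the invariant
measure on lines. The set $K$ meets at most $C(k/L)^D$ grid cubes of side $L$. The
$2L^{2/3}$-parallel set of the part of $K$ in one cube meets at most three slabs. It is
hit by lines of measure at most $CL^{d-1}\vartheta(2L^{-1/3})$. Summing over the cubes
proves the estimate.

Finally, $\vartheta$ is bounded on $(0,1]$, and it tends to zero if $D=d-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}(2),(3) for $D\ge d-1$]
Separate the singular values of $T_n(0)$ above $1$ from the others. By
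Lemma \ref{lem:shadow}, this gives $T_n(0)=T_n'+T_n''$ with
\[
\sum\rank T_n'\le\alpha M,\qquad\sum\|T_n'\|_2^2\le CM,\qquad\sum\|T_n''\|_2^2\le\alpha M .
\]
Let $\eta\le\delta\le1/L$, and write
$Z^{\rm off}(\eta)=\mathcal Z(T')+\mathcal Z(T''+T(\eta)-T(0))$. By Lemma \ref{lem:tri}
and \eqref{eq:ST}, the first term satisfies Lemma \ref{lem:rules}(c). The second
satisfies (d), with $C(\sqrt\alpha+L\delta)$ in place of $\alpha$. Together with
\eqref{eq:diag}, we obtain for large $L$ and small $\delta$
\begin{equation}\label{eq:approx}
[Z(\eta)-Z^{\rm diag}(0)]\le C\bigl((\sqrt\alpha+L\delta)^{1/2}+L^{3/2}\delta\bigr).
\end{equation}
The operator $Z^{\rm diag}(0)$ does not depend on $\eta$. Letting $k\to\infty$, then
$\delta\to0$, then $L\to\infty$ proves (2).

For $\eta=0$, $U$ is a unitary group, and \eqref{eq:oneway} shows
\[
\Im Z^{\rm diag}(0)=\tfrac12\sum_nS_n^\flat\,T_n(0),\qquad
S_n^\flat g=1_{\Sigma_n}w\,U(x_1-(n+1)L)g .
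\]
Here $\sum\|S_n^\flat\|_2^2\le CM$. The part with $T'$ has rank at most $\alpha M$ and
trace norm at most $CM$. The part with $T''$ has trace norm at most $C\sqrt\alpha M$.
Since $s_j\le\|\cdot\|_1/j$, Lemma \ref{lem:rules}(c),(d) give
$[\Im Z^{\rm diag}(0)]\le C\alpha^{1/4}$. As $m_0$ is real, this and \eqref{eq:approx}
prove (3).
\end{proof}

\subsection{Closing the drum}

The outer wall can return only what the fractal radiates. By Proposition
\ref{prop:uniform}(3), that is very little.

\begin{prop}\label{prop:drum}
Suppose Assumptions \ref{ass:drum} and \ref{ass:geo} hold with $D\ge d-1$. Put
$\xi_\Omega=N_\Omega-N_{\Omega\setminus F}\ge0$. If $k_n$ is regular with value $c$, then
$\xi_\Omega(k_n^2)=(c+o(1))k_n^D$.
\end{prop}

\begin{proof}
Let $A^\Omega_t$ and $B^\Omega_t$ be the Dirichlet heat operators of $k\Omega$ and
$k\Omega\setminus K$, extended by zero. Put $V^\Omega_t=A^\Omega_t-B^\Omega_t$. The kernel
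of $V_{1/2}-V^\Omega_{1/2}$ counts paths that meet both $K$ and the complement of
$k\Omega$. These sets are at distance of order $k$. So that kernel obeys
\eqref{eq:gauss} with an extra factor $O(k^{-\infty})$. Also,
$(A_{1/2}-A^\Omega_{1/2})w$ and $(B_{1/2}-B^\Omega_{1/2})w$ have Hilbert--Schmidt norm
$O(k^{-\infty})$. The factorization in Lemma \ref{lem:V} now gives
$\|V-V^\Omega\|_1=O(k^{-\infty})$.

Fix $\sigma>0$, and put $\eta=\sigma/k$. Write $R=(z-A)^{-1}$,
$R_\Omega=(z-A^\Omega)^{-1}$ and $Q_\Omega=J+GR_\Omega G^*\in\mathcal D$. The pair
$A^\Omega,B^\Omega$ has the spectral shift function $e^{-t}\mapsto\xi_\Omega(k^2t)$. By
additivity, it differs in $L^1$ by $O(k^{-\infty})$ from that of the pair
$A^\Omega,A^\Omega-V$. So \eqref{eq:krein} gives
\begin{equation}\label{eq:I}
\mathcal I(k,\sigma):=k^{-D}\int_0^\infty\mathcal P_{\sigma/k}(t)\,\xi_\Omega(k^2t)\,dt
=\frac{\arg Q_\Omega}{\pi k^D}+o(1).
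\end{equation}

Next we compare $Q_\Omega$ with $Q(\eta)$. Take a function in $C_c^\infty(\Omega)$ that
equals $1$ near $F$, and let $\chi$ be its dilation by $k$. The commutator
$\mathcal C=A\chi-\chi A$ has norm $O(1/k)$. Write $\approx$ for equality up to
$O(k^{-\infty})$ in operator norm. From $A^\Omega\chi\approx A\chi$ we get
\[
R_\Omega\chi\approx\chi R+R_\Omega\mathcal CR,\qquad
\chi R_\Omega\approx R\chi-R\mathcal CR_\Omega ,
\]
and therefore
\[
\chi R_\Omega\chi\approx\chi^2R+RYR,\qquad Y=\chi\mathcal C-\mathcal CR_\Omega\mathcal C,
\qquad\|Y\|\le C_\sigma\eta .
\]
Since $\|G-G\chi\|_2=O(k^{-\infty})$, we conclude that
$Q_\Omega-Q(\eta)=GRYRG^*$ up to $O(k^{-\infty})$ in trace norm. The operator $R$ is
normal, and $\Im X(\eta)=|\Im z|\,GR^*RG^*$ with $|\Im z|\asymp\eta$. So both $GR$ and
$RG^*$ have the singular values $(s_j(\Im X(\eta))/|\Im z|)^{1/2}$. Using
$s_{2j-1}(Y_1Y_2)\le s_j(Y_1)s_j(Y_2)$, we find
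\[
\ell(Q_\Omega-Q(\eta))\le C_\sigma\,\ell(\Im X(\eta))+o(1)=o(k^D).
\]
Lemma \ref{lem:arg}(1) and Propositions \ref{prop:uniform}(1) and \ref{prop:core} turn
\eqref{eq:I} into
\begin{equation}\label{eq:Ilim}
\mathcal I(k,1)=O(1),\qquad
\mathcal I(k_n+s,\sigma)\to c\quad\text{for all fixed }s\in\R,\ \sigma>0 .
\end{equation}

It remains to remove the average over this narrow window. Since
$N_{\Omega\setminus F}$ is increasing, Assumption \ref{ass:drum} gives, uniformly for
$-2\le s\le s'\le2$,
\begin{equation}\label{eq:slow}
\xi_\Omega((k+s')^2)-\xi_\Omega((k+s)^2)\le\bigl(C(s'-s)+o(1)\bigr)k^D .
\end{equation}
For $\eps\le1$ and large $k$, the measure $\mathcal P_{\sigma/k}(t)(1+t)^{D/2}dt$ gives
mass at most $C\sigma/\eps$ to the set $|k\sqrt t-k|>\eps$. The total mass of
$\mathcal P_{\sigma/k}$ tends to $1$.

First apply \eqref{eq:slow} on $[k-2,k]$. The bound on $\mathcal I(k-1,1)$ and
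$\xi_\Omega\ge0$ give $\xi_\Omega(k^2)=O(k^D)$. Now apply \eqref{eq:slow} on
$[k_n-2\eps,k_n]$ and on $[k_n,k_n+2\eps]$, and use \eqref{eq:Ilim} with $s=\mp\eps$:
\[
\limsup_n\,\bigl|k_n^{-D}\xi_\Omega(k_n^2)-c\bigr|\le C(\eps+\sigma/\eps).
\]
Take $\sigma=\eps^2$ and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tauber}]
If $\xi(\lambda)/\lambda^{D/2}\to c$, then \eqref{eq:heat} and dominated convergence give
\eqref{eq:c}. Conversely, suppose \eqref{eq:c} holds. By \eqref{eq:heat}, the Laplace
transforms of the positive measures $k^{-D}\xi(k^2t)\,dt$ converge to that of
$c\,t^{D/2}dt$. So the measures converge vaguely. The limit density is smooth at $t=1$.
By the Plemelj formula, every sequence $k_n\to\infty$ is regular with value $c$. Apply
Propositions \ref{prop:core} and \ref{prop:drum}.
\end{proof}

\subsection{Self-conformal sets satisfy the hypotheses}

Two facts remain to be checked. One concerns shadows. The other is the limit
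\eqref{eq:c}, for which we transfer the volume integral to the fractal by a tent
function, as in \cite[Section 4.1]{Bo} and \cite{RZ}.

\begin{lem}\label{lem:geo}
The sets in Theorem \ref{thm:main} satisfy Assumption \ref{ass:geo}.
\end{lem}

\begin{proof}
The covering bound follows from \eqref{eq:mu}. Let $D=d-1$. By \eqref{eq:mu} and
\eqref{eq:dist}, each $F\cap B(x,r)$, $r\le1$, is covered by boundedly many sets
$\phi_\omega F$ of diameter comparable to $r$. So if $\vartheta(\eps)$ does not tend to
zero, there are uniformly bi-Lipschitz maps $f_n:F\to\R^d$, with uniformly bounded
images, and numbers $\eps_n\to0$ such that $\inf_n\Fav((f_nF)_{\eps_n})>0$.

A subsequence of the $f_n$ converges uniformly to a bi-Lipschitz map $f$. The compact
set $fF$ is purely unrectifiable and has finite $\mathcal H^{d-1}$ measure. The
Besicovitch--Federer theorem \cite[Theorem 18.1]{Ma} says that such a set has
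$\Fav(fF)=0$. Hence $\Fav((fF)_\eps)\to0$ as $\eps\to0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:content}
Let $F$ be self-conformal with $D>d-2$. Then $r^{D-d}\,\E|F+r\beta|\asymp1$ for $r\le1$.
This function converges as $r\to0$ in the non-lattice case, and along every sequence
$r=r_0e^{-na}$ in the lattice case.
\end{lem}

\begin{proof}
We first replace the hitting probability by a continuous functional. Let $K$ be any of
the sets $(F-x)/r$, $r\le1$. Since $D>d-2$, \eqref{eq:mu} bounds the capacity of $K$
from below in every ball centered on it of radius at most $1$. So Brownian motion
started within $\eps\le1$ of $y\in K$ hits $K$ before leaving $B(y,4\eps)$ with
probability at least $c_0>0$; see \cite[Chapter 8]{MP}. Iterate this over the radii
$4^j\eps\le\sqrt\eps$. The probability of avoiding $K$ up to time $\frac14$ is then at
most some $\gamma(\eps)$, which tends to zero with $\eps$ and does not depend on $K$.

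On $[0,\frac34]$, the bridge has density at most $2^d$ with respect to Brownian motion.
It is also invariant under time reversal. Hence
\[
\mathbb P\bigl(0<\dist(\beta,K)\le\eps\bigr)\le2^{d+1}\gamma(\eps).
\]
Taking $\dist(0,K)\le\eps$ with $\eps$ small proves the lower bound in the lemma. The
upper bound follows from $|F+r\beta|\le Cr^{d-D}(1+\|\beta\|)^d$, where
$\|\beta\|=\max_{x\in\beta}|x|$. For $R\ge2$ and $\eps\le1$ define
\[
h(K)=\E\Bigl[1_{\|\beta\|<R-1}\bigl(1-\dist(\beta,K)/\eps\bigr)_+\Bigr],\qquad
\mathcal J(t)=e^{t(d-D)}\int h(e^t(F-x))\,dx .
\]
With $r=e^{-t}$, the difference between $\mathcal J(t)$ and $r^{D-d}\E|F+r\beta|$ is at
most
\[
C\,\E\bigl[1_{\|\beta\|\ge R-1}(1+\|\beta\|)^d\bigr]+CR^d\gamma(\eps).
\]
This is small if $R$ is large and then $\eps$ is small. So it suffices to prove the
convergence of $\mathcal J(t)$ for fixed $R$ and $\eps$.

The functional $h$ is invariant under orthogonal maps, and vanishes if $K$ misses
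$B(0,R)$. It changes by $O(\delta)$ if, within $B(0,R)$, each of two sets lies within
$\delta$ of the other. Put $\Upsilon(s)=(1-s/2R)_+$, and for $y\in F$,
\[
f_t(y)=e^{t(d-D)}\int\frac{h(e^t(F-x))\,\Upsilon(e^t|x-y|)}
{\int\Upsilon(e^t|x-y'|)\,d\mu(y')}\,dx .
\]
Where $h\ne0$, the denominator is comparable to $e^{-tD}$. So $f$ is bounded and
continuous for $t\ge0$, and $\mathcal J(t)=\int f_t\,d\mu$ by Fubini's theorem.

The value $f_s(y)$ involves $F$ and $\mu$ only within $B(y,4Re^{-s})$. Suppose $s$ is
large and $B(y,6Re^{-s})\subset O$. Let $\omega$ be any word, and put
$t=s+\tau_\omega(y)$. By \eqref{eq:dist}, on this ball $\phi_\omega$ is within
$O(e^{-s-t})$ of its linearization at $y$, and $|\phi'_\omega|=e^{s-t}(1+O(e^{-s}))$. The
image contains $B(\phi_\omega y,5Re^{-t})$. Substitute the linearization in the
$x$-integral and $\phi_\omega$ in the $y'$-integral. By \eqref{eq:local},
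\begin{equation}\label{eq:cov}
|f_t(\phi_\omega y)-f_s(y)|\le Ce^{-s}.
\end{equation}

Let $\theta(u)=\min(1,u_+)$ and $\chi(u,y)=\theta(u)-\theta(u-\tau(y))$. Fix a large $T$,
and let $t\ge T+1$. Along each code $\omega y$, the numbers
$\chi(t-T-\tau_\omega(y),y)$ telescope to $1$ as $\omega$ runs over the prefixes. So
\eqref{eq:mu} and \eqref{eq:cov} give
\begin{align*}
\mathcal J(t)&=\int\sum_\omega e^{-D\tau_\omega(y)}\,
\chi(t-T-\tau_\omega(y),y)\,f_t(\phi_\omega y)\,d\mu(y)\\
&=\iint\chi(u,y)\,f_{T+u}(y)\,\mathcal N_{t-T,y}(du)\,d\mu(y)+\mathrm{Err},
\end{align*}
where $\mathcal N_{t,y}=\sum_\omega e^{-D\tau_\omega(y)}\delta_{t-\tau_\omega(y)}$. By
Fact \ref{fact:lalley}, these measures are locally bounded, uniformly in $t$ and $y$.
Hence
\[
|\mathrm{Err}|\le Ce^{-T}+C\mu\{y:\dist(y,\R^d\setminus O)\le6Re^{-T}\},
\]
which tends to zero as $T\to\infty$, uniformly in $t$. For $\Psi\in C_c^1(\R)$,
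integration by parts gives
\[
\int\Psi\,d\mathcal N_{t,y}=\int e^{-Dv}\#\{\omega:\tau_\omega(y)\le v\}\,
(D\Psi+\Psi')(t-v)\,dv .
\]
So Fact \ref{fact:lalley} also shows that $\mathcal N_{t,y}$ converges vaguely as
$t\to\infty$, or along every progression $t_0+a\mathbb N$ in the lattice case. By
dominated convergence, the main term converges for each $T$. Therefore $\mathcal J(t)$
converges too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Theorem \ref{thm:tauber} and Lemmas \ref{lem:geo} and
\ref{lem:content}.

In the lattice case, Lemma \ref{lem:content} and \eqref{eq:heat} show that the measures
$k^{-D}\xi(k^2t)\,dt$ converge vaguely along $k=e^{na}$. By Theorem \ref{thm:bound},
the limit has a density $g(t)\le Ct^{D/2}$. It is nonzero by the lower bound in
Lemma \ref{lem:content}. Replacing $n$ by $n+1$ shows that
$g(t)=c(\frac12\log t)\,t^{D/2}$, with $c$ of period $a$.

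Along $k=e^{s+na}$, the limit density is $e^{-Ds}g(e^{2s}t)$. By the theorems of Fatou
and Privalov, the Cauchy integral of a compactly supported bounded density has a finite
vertical limit at almost every point. Its imaginary part is $\pi$ times the density.
The kernel in \eqref{eq:Phi} differs from $(t-1-i\eta)^{-1}$ by a function that is
regular at $t=1$, $\eta=0$. So for almost every $s$, the sequence $e^{s+na}$ is regular
with value $c(s)$. Apply Propositions \ref{prop:core} and \ref{prop:drum}.
\end{proof}

\section{Appendix: Arguments of determinants}

Let $J$ be a self-adjoint unitary on a Hilbert space. Let $\mathcal D$ be the convex
set of operators $Q=J+X$, where $X$ is of trace class and $\Im\langle Xv,v\rangle>0$ for
all $v\ne0$. Each such $Q$ is injective and Fredholm of index zero, hence invertible.
So $\arg\det JQ$ has a unique continuous branch $\arg Q$ on $\mathcal D$ that tends to
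zero with $\|X\|_1$.

\begin{lem}\label{lem:arg}
Let $Q,Q'\in\mathcal D$.
\begin{enumerate}
\item $|\arg Q|\le5\,\ell(Q-J)$.
\item If $|Q'|$ has at most $r$ eigenvalues below $\eps<1$, then
\[
|\arg Q-\arg Q'|\le2\pi r+45\,\eps^{-2}\ell(Q-Q').
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu_j$ be the eigenvalues of $Y=Q'^{-1}(Q-Q')$. Along the segment from $Q'$ to $Q$,
the determinant is multiplied by $\prod_j(1+s\nu_j)$, $0\le s\le1$. No factor vanishes.
The argument of the $j$-th factor changes by at most
$\pi\min(1,|\nu_j|)\le5\log(1+|\nu_j|)$. By Weyl's inequality,
\begin{equation}\label{eq:segment}
|\arg Q-\arg Q'|\le\min\bigl(\pi\rank Y,\ 5\,\ell(Y)\bigr).
\end{equation}
The same argument with $J$ in place of $Q'$ proves (1).

For (2), let $\Pi$ be the spectral projection of $|Q'|$ for $[0,\eps)$. By
\eqref{eq:segment}, adding $i\Pi$ to $Q$ or to $Q'$ changes its argument by at most
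$\pi r$. Let $\|v\|=1$, and suppose $t=\|(Q'+i\Pi)v\|\le1$. Taking imaginary parts of
$\langle(Q'+i\Pi)v,v\rangle$ gives $\|\Pi v\|^2\le t$. Hence
\[
\eps(1-\sqrt t)\le\eps\|(1-\Pi)v\|\le\|Q'v\|\le t+\sqrt t ,
\]
so $t\ge\eps^2/9$. Thus $\|(Q'+i\Pi)^{-1}\|\le9\eps^{-2}$. Apply \eqref{eq:segment} to
$Q+i\Pi$ and $Q'+i\Pi$.
\end{proof}

\section{Appendix: Examples}

Contract the unit square towards its four corners by the ratios
$\frac13,\frac14,\frac14,\frac16$. The ratios sum to one, so the attractor $F$ has
$D=1$. It is non-lattice. After projection to either axis, two of the maps share a
fixed point and commute. So the distinct projected maps of second level have ratios
with sum less than one, and both projections of $F$ are null. Hence $F$ is purely
unrectifiable. For $\Omega=(-1,2)^2$, Theorem \ref{thm:main} gives
\[
N_{\Omega\setminus F}(\lambda)=\frac9{4\pi}\lambda-\Bigl(\frac3\pi+c\Bigr)\sqrt\lambda
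+o(\sqrt\lambda),\qquad c>0 .
\]
If all four ratios equal $\frac14$, we obtain the four-corner Cantor set, and part (2)
applies with $a=\log4$.

The Julia set of $z^2-6$ is generated by the maps $\pm\sqrt{z+6}$ on the disc $|z|<4$.
Their derivatives have modulus at most $1/(2\sqrt2)$, so $0<D<1$. At the fixed points $3$
and $-2$ the moduli are $\frac16$ and $\frac14$, so the system is non-lattice. The
scattering phase of this Cantor set in the plane is asymptotic to $c\lambda^{D/2}$ with
$c>0$.

\begin{thebibliography}{PRSS}
\bibitem[Be]{Be} M. V. Berry, \emph{Distribution of modes in fractal resonators}, in:
Structural Stability in Physics, Springer, 1979.
\bibitem[Bo]{Bo} T. J. Bohl, \emph{Fractal curvatures and Minkowski content of
self-conformal sets}, arXiv:1211.3421.
\bibitem[BC]{BC} J. Brossard, R. Carmona, \emph{Can one hear the dimension of a
fractal?}, Comm. Math. Phys. 104 (1986).
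\bibitem[CS]{CS} S. N. Chandler-Wilde, S. Sadeghi, \emph{Integral equation methods for
scattering by general compact obstacles: wavenumber-explicit estimates},
arXiv:2601.19456.
\bibitem[Ch]{Ch} T. Christiansen, \emph{Spectral asymptotics for compactly supported
perturbations of the Laplacian on $\R^n$}, Comm. Partial Differential Equations 23 (1998).
\bibitem[CrS]{CrS} W. Craig, B. Simon, \emph{Subharmonicity of the Lyaponov index},
Duke Math. J. 50 (1983).
\bibitem[FV]{FV} J. Fleckinger-Pell\'e, D. Vassiliev, \emph{An example of a two-term
asymptotics for the ``counting function'' of a fractal drum}, Trans. Amer. Math. Soc.
337 (1993).
\bibitem[GK]{GK} I. Gohberg, M. Krein, \emph{Theory and applications of Volterra
operators in Hilbert space}, Amer. Math. Soc., 1970.
\bibitem[Iv]{Iv} V. Ivrii, \emph{Second term of the spectral asymptotic expansion of the
Laplace--Beltrami operator on manifolds with boundary}, Funct. Anal. Appl. 14 (1980).
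\bibitem[JK]{JK} A. Jensen, T. Kato, \emph{Asymptotic behavior of the scattering phase
for exterior domains}, Comm. Partial Differential Equations 3 (1978).
\bibitem[KS]{KS} S. Kombrink, L. Schmidt, \emph{On bounds for the remainder term of
counting functions of the Neumann Laplacian on domains with fractal boundary},
arXiv:2312.12308.
\bibitem[La]{La} S. Lalley, \emph{Renewal theorems in symbolic dynamics, with
applications to geodesic flows, noneuclidean tessellations and their fractal limits},
Acta Math. 163 (1989).
\bibitem[Lap]{Lap} M. Lapidus, \emph{Fractal drum, inverse spectral problems for elliptic
operators and a partial resolution of the Weyl--Berry conjecture}, Trans. Amer. Math.
Soc. 325 (1991).
\bibitem[LP1]{LP1} M. Lapidus, C. Pomerance, \emph{The Riemann zeta-function and the
one-dimensional Weyl--Berry conjecture for fractal drums}, Proc. London Math. Soc. 66
(1993).
\bibitem[LP2]{LP2} M. Lapidus, C. Pomerance, \emph{Counterexamples to the modified
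Weyl--Berry conjecture on fractal drums}, Math. Proc. Cambridge Philos. Soc. 119 (1996).
\bibitem[LV]{LV} M. Levitin, D. Vassiliev, \emph{Spectral asymptotics, renewal theorem,
and the Berry conjecture for a class of fractals}, Proc. London Math. Soc. 72 (1996).
\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces},
Cambridge Univ. Press, 1995.
\bibitem[MU]{MU} R. D. Mauldin, M. Urba\'nski, \emph{Dimensions and measures in infinite
iterated function systems}, Proc. London Math. Soc. 73 (1996).
\bibitem[Me]{Me} R. Melrose, \emph{Weyl asymptotics for the phase in obstacle
scattering}, Comm. Partial Differential Equations 13 (1988).
\bibitem[MV]{MV} S. Molchanov, B. Vainberg, \emph{On spectral asymptotics for domains
with fractal boundaries}, Comm. Math. Phys. 183 (1997).
\bibitem[MP]{MP} P. M\"orters, Y. Peres, \emph{Brownian motion}, Cambridge Univ. Press,
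2010.
\bibitem[PRSS]{PRSS} Y. Peres, M. Rams, K. Simon, B. Solomyak, \emph{Equivalence of
positive Hausdorff measure and the open set condition for self-conformal sets}, Proc.
Amer. Math. Soc. 129 (2001).
\bibitem[PP]{PP} V. Petkov, G. Popov, \emph{Asymptotic behaviour of the scattering phase
for non-trapping obstacles}, Ann. Inst. Fourier 32 (1982).
\bibitem[Pu]{Pu} A. Pushnitski, \emph{Representation for the spectral shift function for
perturbations of a definite sign}, St. Petersburg Math. J. 9 (1998).
\bibitem[RZ]{RZ} J. Rataj, M. Z\"ahle, \emph{Curvature densities of self-similar sets},
Indiana Univ. Math. J. 61 (2012).
\bibitem[Sa]{Sa} Yu. Safarov, \emph{Fourier Tauberian theorems and applications},
J. Funct. Anal. 185 (2001); arXiv:math/0003014.
\bibitem[SC]{SC} \emph{Counterexamples to the modified Weyl--Berry conjecture on simply
connected fractal drums}, arXiv:2612.17027.
\bibitem[Si]{Si} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer.
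Math. Soc., 2005.
\bibitem[So]{So} A. V. Sobolev, \emph{Efficient bounds for the spectral shift function},
Ann. Inst. H. Poincar\'e Phys. Th\'eor. 58 (1993).
\bibitem[Ya]{Ya} D. Yafaev, \emph{Mathematical scattering theory: general theory}, Amer.
Math. Soc., 1992.
\end{thebibliography}

\end{document}
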